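\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\PP}{\mathbb P}
\newcommand{\TT}{\mathbb T_\omega}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\st}[1]{|\!|\!|#1|\!|\!|_T}
\newcommand{\reg}[1]{\langle\!\langle #1\rangle\!\rangle_T}

\title[The Minkowski space in Horndeski theories]
{Global stability of the Minkowski space in Horndeski theories of gravity}
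\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that small asymptotically flat data generate global, causally geodesically complete solutions in the Horndeski theories of gravity without a scalar potential, in particular in Einstein-scalar-Gauss-Bonnet gravity. No symmetry of the data and no smallness of the coupling functions is assumed. We work in an elliptic gauge, in which the radiative fields satisfy a null condition. This gauge is not Lorentz invariant, and the proof is built on the boost-free energy method of Hidano and Zha.
\end{abstract}

\maketitle

\section{Introduction}
This paper deals with the Cauchy problem in three space dimensions for a Lorentzian metric $g$ and a scalar field $\phi$ governed by the Horndeski action \cite{Ho}, \cite{DGSZ}
\begin{equation}\label{action}
\int\bigl(R+X+G_2+G_3\Box_g\phi+L_4+L_5+f(\phi)\mathcal G\bigr)\sqrt{-g}\,dt\,dx,
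\end{equation}
where
\begin{align*}
L_4&=G_4R+(\p_XG_4)\bigl((\Box_g\phi)^2-\phi_{;\mu\nu}\phi^{;\mu\nu}\bigr),\\
L_5&=G_5G^{\mu\nu}\phi_{;\mu\nu}
-\tfrac16(\p_XG_5)\bigl((\Box_g\phi)^3-3(\Box_g\phi)\phi_{;\mu\nu}\phi^{;\mu\nu}
+2\phi_{;\mu}{}^{\nu}\phi_{;\nu}{}^{\rho}\phi_{;\rho}{}^{\mu}\bigr).
\end{align*}
Here $X:=-\frac12\phi_{;\mu}\phi^{;\mu}$, and $R$, $G_{\mu\nu}$, $\mathcal G$ are the scalar curvature, the Einstein tensor and the Gauss-Bonnet invariant. The functions $G_i(\phi,X)$ and $f(\phi)$ are smooth. We suppose
\begin{equation}\label{norm}
G_2(\phi,0)\equiv0,\qquad \p_XG_2=\p_\phi G_3=G_4=\p_\phi G_4=0\quad\text{at }(0,0).
\end{equation}
The first condition excludes a potential, and the second normalizes the quadratic part of the action. Writing the variation of (\ref{action}) as $\int(-E^{\mu\nu}\delta g_{\mu\nu}+E_\phi\delta\phi)\sqrt{-g}\,dt\,dx$, we obtain the field equations
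\begin{equation}\label{field}
E_{\mu\nu}=0,\qquad E_\phi=0.
\end{equation}
Only the following properties of them will be used.
\begin{itemize}
\item[(H1)] They come from an action invariant under all diffeomorphisms, and $E_{\mu\nu}$, $E_\phi$ are smooth covariant functions of $g$, $\phi$, $\phi_{;\mu}$, $\phi_{;\mu\nu}$ and the curvature tensor.
\item[(H2)] They hold whenever $g$ is flat and $\phi$ is constant.
\item[(H3)] At the Minkowski metric $g_0$ and $\phi=0$, the linearization of $(E_{\mu\nu},E_\phi)$ is that of $(G_{\mu\nu},\Box_g\phi)$.
\end{itemize}
The system (\ref{field}) is in general fully nonlinear. Its local solvability was settled by Kov\'acs and Reall \cite{KR}:

\begin{theorem}\label{thmKR}
In a modified harmonic gauge, the Horndeski equations are strongly hyperbolic at weak coupling, that is, as long as their principal part is close to that of the Einstein-scalar field equations. The Cauchy problem is locally well posed for weakly coupled data.
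\end{theorem}

\begin{remark}
The gauge of \cite{KR} uses two auxiliary metrics whose light cones differ from that of $g$. In the usual harmonic gauge, strong hyperbolicity fails for general theories even at weak coupling \cite{PR}, \cite{Pa}. An elliptic gauge of Andersson-Moncrief type \cite{AM} was used in \cite{Ko} for the local problem in a subclass. For large data, loss of hyperbolicity has been observed numerically \cite{RP}. See \cite{RTW}, \cite{TO} for shock formation in these and related theories.
\end{remark}

For the Einstein equations, the stability of the Minkowski space is due to Christodoulou and Klainerman \cite{CK}. Lindblad and Rodnianski \cite{LR} proved it in the harmonic gauge and included a scalar field. Among the many extensions we mention \cite{Bi}, \cite{HV}, \cite{IP}, the work \cite{LM} on $f(R)$ gravity, and the survey \cite{Sh}. In those works all fields have the characteristic cone of $g$. In (\ref{field}) the three polarizations are coupled in the principal part, and their cones are split by the curvature and by $\phi_{;\mu\nu}$. As far as we know, global existence for small data without symmetry has been open in this situation. Our aim is to prove it.

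To state the result, we write
\[
g=-N^2dt^2+\bar g_{ij}(dx^i+\beta^idt)(dx^j+\beta^jdt),
\]
and set $n:=N^{-1}(\p_t-\beta)$, $k:=N^{-1}(\p_t\bar g-\mathcal L_\beta\bar g)$, $\Pi:=n\phi$. From now on $\nabla$, $\Delta$, $\dv$, $\tr$ refer to the Euclidean metric $\Id$ of $\R^3$, and $\Box:=\p_t^2-\Delta$. A symmetric tensor is called TT if its trace and divergence vanish, and $\PP$ is the orthogonal projection onto such tensors. We use the following variant of the gauge of Dirac \cite{Di} and Arnowitt, Deser and Misner \cite{ADM}:
\begin{equation}\label{gauge}
\bar g=(1+\psi)\Id+\gamma\ \text{ with $\gamma$ TT},\qquad \tr k=0.
\end{equation}
Then $k=\PP k+\mathbb LV$ for a vector field $V$, where $\mathbb LV$ is the trace-free part of $\mathcal L_V\Id$. We group the unknowns as
\begin{gather*}
u:=(\gamma,\phi),\qquad v:=(\PP k,\Pi),\qquad e:=(\psi,V,N-1,\beta),\\
U:=(u,e),\qquad w:=(\nabla u,v),\qquad W:=(w,\nabla e).
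\end{gather*}
A pair consisting of a TT tensor and a scalar will also be called TT, and $\PP$ acts as the identity on scalars. The free data are two TT pairs $u_0$, $v_0$, and we measure them by
\[
D(u_0,v_0):=\sum_{|\alpha|\le100}\sup_x\,\jb{x}^{1+|\alpha|}\bigl(|\p_x^\alpha u_0|+\jb{x}|\p_x^\alpha v_0|\bigr).
\]

\begin{theorem}\label{main}
Suppose {\rm(H1)--(H3)}, and let $0<\delta_0<1$. There exist $\e_0,C>0$ such that if $\e:=D(u_0,v_0)\le\e_0$, then $(\ref{field})$, $(\ref{gauge})$ has a unique solution on $\R\times\R^3$ with $(u,v)=(u_0,v_0)$ at $t=0$, $U\in C(\R;L^6)$, $W\in C(\R;H^{20})$, and
\begin{equation}\label{final}
\|W(t)\|_{H^{20}}+\jb{t}^{1-\delta_0}\sum_{|\alpha|\le2}\|\p_{t,x}^\alpha(g-g_0,\phi)(t)\|_{L^\infty}\le C\e,\qquad t\in\R.
\end{equation}
The space-time $(\R^4,g)$ is globally hyperbolic and causally geodesically complete.
\end{theorem}

The constraint equations are solved in the course of the proof, and the condition $\tr k=0$ plays the part of the maximality condition in \cite{CK}. The data may have arbitrary tails of order $|x|^{-1}$. We have not tried to lower the number of derivatives. For the Einstein equations themselves, slower decay is known to suffice (see \cite{Bi}, \cite{Sh}).

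Choosing $G_2=h(\phi)X^2$ and $G_3=G_4=G_5=0$, we get:

\begin{theorem}
The conclusions of Theorem $\ref{main}$ hold for the Einstein-scalar-Gauss-Bonnet Lagrangian $R+X+h(\phi)X^2+f(\phi)\mathcal G$, for arbitrary smooth functions $h$ and $f$.
\end{theorem}

The gauge (\ref{gauge}) rules out the Lorentz boosts, and it also rules out compact supports. Hidano and Zha \cite{HZ}, continuing \cite{Zha}, showed how to do without both for a system satisfying the weak null condition. They combine the ghost weight of Alinhac \cite{Al}, the Klainerman-Sideris inequality \cite{KS}, and space-time $L^2$ estimates \cite{KSS}, \cite{MS} on dyadic time intervals, and let different energies grow at different slow rates. This scheme is the skeleton of our proof. The ordering of the energies by the number of rotations and scalings is taken from Lindblad \cite{Li}.

Three further points are needed. First, the principal symbol of an Euler-Lagrange system is symmetric, a fact also exploited in \cite{PR}, \cite{KR}. This gives an energy identity, and the energy is coercive in our gauge because $e$ is quadratically small. Second, covariance forces a null condition on the interactions of $u$. Third, the parts of $U$ with frequency about $1/t$ are of size $1/t$ and have no null structure. They carry the mass and the nonlinear memory \cite{Ch}, and a direct estimate of them does not close the continuity argument. We show that they are generated by one scalar density, which is almost conserved along the rays $x/t=\mathrm{const}$. Their size at time $t$ is therefore controlled by the energy at time $t^\theta$, with $\theta$ small.

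The plan of the paper is the following. Section 2 contains the structure of the equations and the basic inequalities, and Section 3 the local theory. Decay estimates are proved in Section 4, and space-time $L^2$ estimates in Section 5. Section 6 treats the low frequencies and Section 7 the energy. Theorem \ref{main} is proved in Section 8.

\section{Preliminaries}
By the Gauss and Codazzi equations, the components of the curvature and of $\phi_{;\mu}$, $\phi_{;\mu\nu}$ in the frame $(n,\p_i)$ are functions of $(\bar g,k,\phi,\Pi)$ and their spatial derivatives. The exceptions are $R_{ninj}$ and $\phi_{;nn}$, which determine $\p_tk$ and $\p_t\Pi$. By (H3) and the implicit function theorem, for small fields the equations
\begin{equation}\label{evol}
E_{ij}-\tfrac12(g^{\mu\nu}E_{\mu\nu})\bar g_{ij}=0,\qquad E_\phi=0
\end{equation}
can be solved for these exceptional components. We insert the result in $E_{nn}=E_{ni}=0$. Displaying the linear terms, which are those of the Einstein equations, we see that under (\ref{gauge}) the system (\ref{field}) is equivalent to
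\begin{gather}
\p_t\bar g=k+\mathcal L_\beta\Id+A_1,\qquad \p_t\phi=\Pi+A_2,\label{a1}\\
\p_tk=\Delta\gamma+\nabla^2(\psi+2N)+(\Delta\psi)\Id+F_1,\qquad \p_t\Pi=\Delta\phi+F_2,\label{a2}\\
2\Delta\psi=\varrho,\qquad \dv k=J.\label{a3}
\end{gather}
Here $A_1:=(N-1)k+\mathcal L_\beta(\bar g-\Id)$ and $A_2:=(N-1)\Pi+\beta\cdot\nabla\phi$. The terms $F_1,F_2,\varrho,J$ are smooth functions of $(U,W,\nabla W)$ vanishing to second order at $0$, and $\varrho$, $J$ do not involve $N$, $\beta$. Applying $\PP$, we get
\begin{equation}\label{hyp}
\p_tu=v+\PP(A_1,A_2),\qquad \p_tv=\Delta u+\PP(F_1,F_2).
\end{equation}
The constraints (\ref{a3}) and the preservation of (\ref{gauge}) give the elliptic system
\begin{equation}\label{ell}
\begin{gathered}
2\Delta\psi=\varrho,\qquad \dv\mathbb LV=J,\qquad \Delta N=-\varrho-\tfrac12\tr F_1,\\
\dv\mathbb L\beta=-J-\dv\bigl(A_1-\tfrac13(\tr A_1)\Id\bigr).
\end{gathered}
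\end{equation}
Applying $\Delta\tr-\dv\dv$ to (\ref{a1}), we also get
\begin{equation}\label{cons}
\p_t\varrho+\dv J=(\Delta\tr-\dv\dv)A_1.
\end{equation}

We need the second-order form of the equations as well. Put $\Psi:=(\bar g-\Id,\phi,N-1,\beta)$, and let $-\cE$ be the variational derivative of the action with respect to $\Psi$. We identify $u$ with $(\gamma,\phi,0,0)$ and set $\Psi_e:=\Psi-u$. By $\p'\Psi$ we mean all first derivatives of $\Psi$ except $\p_tN$ and $\p_t\beta$. Let $H^{\mu\nu}=H^{\nu\mu}$ be the matrices $\p\cE/\p(\p_\mu\p_\nu\Psi)$, with values $H_0^{\mu\nu}$ at $\Psi\equiv0$. By (H3),
\begin{equation}\label{lin}
H_0^{\mu\nu}\p_\mu\p_\nu u=(\tfrac12\Box\gamma,\Box\phi,0,0),
\end{equation}
while $H_0^{\mu\nu}\p_\mu\p_\nu\Psi_e$ is orthogonal in $L^2(\R^3)$ to every TT pair.

In the next lemma, $c$ stands for smooth coefficients and $\tilde W:=(W,\nabla W)$.

\begin{lemma}\label{struct}
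{\rm(i)} Each $F\in\{F_1,F_2,\varrho,J,\nabla A_1,\nabla A_2\}$ has the form
\[
F=\dv A+Q,\qquad A=\sum c(U)\,U\,W,\qquad Q=\sum c(U,\tilde W)\,\tilde W\,\tilde W.
\]
{\rm(ii)} $\cE$ is a smooth function of $(\Psi,\p\Psi,\p\p'\Psi)$ which vanishes when $\p'\Psi$ and $\p\p'\Psi$ do. The matrices $H^{\mu\nu}$ are symmetric. The quadratic part of $\cE$ is
\[
\cE_{02}(\Psi,\p^2\Psi)+\cE_{11}(\p\Psi,\p\Psi)+\cE_{22}(\p^2\Psi,\p^2\Psi),
\]
where the $\cE_{ij}$ are bilinear, and symmetric if $i=j$.
\end{lemma}

\begin{proof}
Covariance under $(t,x)\mapsto(-t,-x)$ shows that the equations are even in the first derivatives. With (H2), this gives $F=b^l(U)\p_lW+O(|\tilde W|^2)$, where $b^l(0)=0$. We take $A^l=b^l(U)W$. The first claim in (ii) holds because $(k,\Pi)=c(\Psi)\p'\Psi$ and time derivatives enter the equations only through $k,\Pi,\p_tk,\p_t\Pi$. The linearization of an Euler-Lagrange operator is formally self-adjoint, so $H^{\mu\nu}$ is symmetric. The last claim follows from evenness.
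\end{proof}

We keep the letters $F$, $A$, $Q$ for any of these terms, and write $Q_F$ when $F$ must be specified. We have $Q_F=0$ for $F=\nabla A_i$. By (\ref{ell}), $\nabla^2e$ is obtained from the terms $F$ by Fourier multipliers homogeneous of degree $0$.

For $\omega\in S^2$, put $\hat\omega:=(-1,\omega)$. Let $\TT$ be the space of pairs $(\gamma,\phi)$ with $\gamma$ a symmetric matrix, $\tr\gamma=0$, $\gamma\omega=0$, and $\phi\in\R$. A \emph{plane wave} is a field with $e=0$, $u=y(\omega\cdot x-t)$, $v=\p_tu$, where $\omega$ is fixed and $y$ takes values in $\TT$. We denote by $Q_F^{(2)}$ the quadratic part of $Q_F$.

\begin{lemma}\label{null}
{\rm(i)} For $y_1,y_2,y_3\in\TT$, we have
$\cE_{ij}(\hat\omega^{\otimes i}y_1,\hat\omega^{\otimes j}y_2)\cdot y_3=0$.

\noindent{\rm(ii)} On plane waves, $Q^{(2)}_F=c_F(\omega)Q^{(2)}_\varrho$, where $c_\varrho=1$, $c_J=\omega$, $c_{F_1}=-\omega\otimes\omega$, and $c_F=0$ otherwise.
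\end{lemma}

\begin{proof}
We use the boost weight argument familiar from the study of exact plane waves (cf.\ \cite{HS}). Put $q=\omega\cdot x-t$ and $p=\omega\cdot x+t$. The boost $(q,p)\mapsto(sq,p/s)$ pulls the plane wave $y(q)$ back to $y(sq)$. At $q=0$, it multiplies $E_\phi$, and each component of $E_{\mu\nu}$ in the coordinates $(q,p,x^\perp)$ other than $E_{qq}$, by some $s^j$ with $j\le1$. On the other hand, these quantities are $O(s^2)$ as $s\to0$, by (H2) and evenness. Hence they vanish. That is, on plane waves
\[
E_{\mu\nu}=\xi\,\hat\omega_\mu\hat\omega_\nu,\qquad E_\phi=0
\]
for a scalar $\xi$, and $\xi$ is at least quadratic in $y$ by (H3).

Since $\omega\otimes\omega$ is orthogonal to $\TT$, the quadratic part of $\cE\cdot y_3$ vanishes. The values of $y,y',y''$ at a point are arbitrary, so (i) follows by polarization. Comparison with (\ref{a2}), (\ref{a3}) gives $F_1=-2\xi\,\omega\otimes\omega$, $F_2=0$, $\varrho=2\xi$, $J=2\xi\omega$ modulo cubic terms. Thus $F=c_F\varrho$ to second order. This identity holds separately for the terms bilinear in $(y,y'')$, which come from $b^l(U)\p_lW$. It therefore holds for $(\p_lb^l(U))W$ too, since that is the same bilinear form evaluated at $(y',y')$. Subtracting both, we obtain (ii).
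\end{proof}

From now on the data are placed at $t=1$, we take $t\ge1$, and
\[
r:=|x|,\qquad\omega:=x/r,\qquad\sigma:=\min\{|t-r|,t\}.
\]
Let $\chi_1$ be the characteristic function of $\{r\le t/2\}$, and $\chi_2:=1-\chi_1$. By $\Gamma$ we mean the rotations $\Omega$, acting on tensors as Lie derivatives, and $S:=t\p_t+x\cdot\nabla$. We let $S$ act as $S+1$ on $W$, $A$, $\p\Psi$, and as $S+2$ on $F$, $Q$, $\cE$. Then the relations (\ref{hyp})--(\ref{cons}) and $F=\dv A+Q$ remain true when
\[
Z^a:=\p_t^j\p_x^\alpha\Gamma^b,\qquad |a|:=j+|\alpha|+|b|,
\]
is applied to all the quantities in them. We consider only those $Z^a$ with
\begin{equation}\label{adm}
j\le2,\qquad |b|\le17,\qquad|a|\le20.
\end{equation}

We write $\|\cdot\|_p$ for the norm of $L^p(\R^3)$, and $\|f\|_\omega:=\|f(r\,\cdot)\|_{L^2(S^2)}$. Let $P_\lambda$ $(\lambda\in2^{\mathbb Z})$ be radial Littlewood-Paley projections. We use the norms
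\begin{gather*}
\|f\|_B:=\|f\|_2+\sup_\lambda\lambda^{-1/2}\|P_\lambda f\|_2,\qquad
\|f\|_Y:=\sup_rr\|f\|_\omega,\\
\|f\|_{Y'}:=\int_0^\infty r\|f\|_\omega\,dr,\qquad
[f]:=\|f\|_\infty+\sum_{|b|\le2}\|r^{-1}\log(2+r)\,\Omega^bf\|_2.
\end{gather*}
The embedding $H^2(S^2)\subset L^\infty(S^2)$ is used without mention. For functions vanishing at infinity, we recall the Hardy, Sobolev and trace inequalities
\begin{gather}
\|f/r\|_2+\sup_rr^{1/2}\|f\|_\omega\le C\|\nabla f\|_2,\qquad\|f\|_\infty\le C\|\nabla f\|_{H^1},\label{sob}\\
\|f\|_Y^2\le2\|f\|_2\|\nabla f\|_2,\qquad
\|\jb{\sigma}^{1/2}f\|_Y\le C\bigl(\|f\|_2+\|\jb{\sigma}\nabla f\|_2\bigr).\label{trace}
\end{gather}
The inequalities (\ref{sob}) hold on the ball $\{r\le t/2\}$ if $Ct^{-1}\|\chi_1f\|_2$ is added on the right. By (\ref{trace}) and Bernstein's inequality,
\begin{equation}\label{bern}
\|P_\lambda f\|_\omega\le C\min\{\lambda^{3/2},\lambda^{1/2}r^{-1}\}\|P_\lambda f\|_2.
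\end{equation}
Summation over $\lambda$ and H\"older's inequality give
\begin{gather}
r\|f\|_\omega\le C\log(2+r)\|\nabla f\|_B,\qquad\|f\|_4\le C\|\nabla f\|_B,\label{logb}\\
\|fh\|_2\le C\min\{\|\nabla f\|_B,\|f\|_Y\}[h],\qquad\|fh\|_2+\|fh\|_{Y'}\le C\|f\|_2[h].\label{prod}
\end{gather}
By Bernstein's inequality and the dual form of (\ref{bern}), $F=\dv A+Q$ satisfies
\begin{equation}\label{PF}
\|P_\lambda F\|_2\le C\min\bigl\{\lambda^{3/2}(\|A\|_{3/2}+\|Q\|_1),\ \lambda\|A\|_2+\lambda^{1/2}\|Q\|_{Y'}\bigr\}.
\end{equation}

In the rest of this section, $(u,v)$ is any solution of
\[
\p_tu=v+f_1,\qquad\p_tv=\Delta u+f_2,
\]
and we put $w:=(\nabla u,v)$, $f:=(\nabla f_1,f_2)$, $\cT w:=\nabla u+\omega v$. Let $\p_\circ^ju$ be the tensor obtained from $\p^ju$ on replacing $\p_tu$ by $v$ and $\p_t^2$ by $\Delta$. If $u$ and $v$ are TT, then at each point
\begin{equation}\label{jet}
|\p_\circ^ju-\hat\omega^{\otimes j}y|\le C|\cT\nabla^{j-1}w|\quad\text{for some }y\in\TT\qquad(j\ge1).
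\end{equation}
Indeed, $\nabla u=-\omega v+\cT w$, and the divergence condition shows that $v$ is within $C|\cT w|$ of $\TT$. For $j\ge2$, we apply this to $\nabla^{j-1}u$ and use the symmetry of $\nabla^ju$.

The next lemma is the Klainerman-Sideris inequality \cite{KS} in first-order form.

\begin{lemma}\label{KS}
There holds $\|\sigma\nabla w\|_2\le C\sum_{|b|\le1}\|\Gamma^bw\|_2+Ct\|f\|_2$.
\end{lemma}

\begin{proof}
We compute $Sw$ from the equations, noting that $r\p_r\nabla u-x\Delta u$ consists of angular derivatives of $\nabla u$. We find that $t\nabla v+x\Delta u$ and $t\Delta u+r\p_rv$ are $O(|w|+|\Gamma w|+t|f|)$. Taking linear combinations, we get the same bound for $\sigma\nabla v$ and $\sigma\Delta u$. Two integrations by parts give $\|\sigma\nabla^2u\|_2\le C(\|\sigma\Delta u\|_2+\|\nabla u\|_2)$.
\end{proof}

\begin{lemma}\label{KSLP}
Suppose $\|P_\lambda h\|_2+\|\sigma\nabla P_\lambda h\|_2\le K\min\{1,\lambda^{1/2}\}$ for all $\lambda$. Then $\|h\|_{L^2(\sigma\ge R)}\le CKR^{-1/2}$. If $h=\nabla\varphi$ with $\varphi\in L^6$, then $\|\chi_1\varphi\|_\infty\le CKt^{-1}\log(2t)$.
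\end{lemma}

\begin{proof}
The weight $m:=1+\lambda\sigma$ satisfies $m(x)\le m(x')(1+\lambda|x-x'|)$. Both $P_\lambda h$ and $P_\lambda\varphi$ are convolutions of $\nabla P_\lambda h$ with Schwartz kernels of width $1/\lambda$. Hence
\[
\|mP_\lambda h\|_2+\lambda^{-1/2}\|mP_\lambda\varphi\|_\infty\le CK\min\{1,\lambda^{1/2}\},
\]
and it remains to sum over $\lambda$.
\end{proof}

For $T\in\{1,2,4,\dots\}$, let $I_T$ be the part of $[T,2T]$ on which the solution is considered, and let $\iint$ denote integration over $I_T\times\R^3$. Set
\begin{align*}
\st{w}^2&:=\sup_{I_T}\|w\|_2^2+\iint\bigl(\jb{\sigma}^{-1}|\cT w|^2+\jb{r}^{-1}|w|^2\bigr),\\
\reg{w}&:=\sup_{I_T}\sum_{|\alpha|+|b|\le3}\bigl(\|\p_x^\alpha\Gamma^bw\|_2+t\|\p_x^\alpha\Gamma^bf\|_2\bigr).
\end{align*}
The following combines the ghost weight estimate \cite{Al} with the space-time $L^2$ estimate of \cite{KSS}, \cite{MS}.

\begin{lemma}\label{ghost}
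Let $\mathcal M$ range over the operators $\arctan(r-t-q_0)\p_t$ $(q_0\in\R)$ and $(R+r)^{-1}(r\p_r+1)$ $(R\ge1)$. For vector-valued $\varphi$,
\begin{equation}\label{mult}
\st{(\nabla\varphi,\p_t\varphi)}^2\le C\log(2T)\Bigl(\sup_{I_T}\|\p\varphi\|_2^2+\sup_{\mathcal M}\Bigl|\iint\Box\varphi\cdot\mathcal M\varphi\Bigr|\Bigr).
\end{equation}
Moreover, $\st{w}\le C\log(2T)\sup_{I_T}(\|w\|_2+t\|f\|_2)$.
\end{lemma}

\begin{proof}
After integration by parts, the first multiplier controls $\iint\jb{r-t-q_0}^{-2}|\nabla\varphi+\omega\p_t\varphi|^2$, and the second controls $R^{-1}\iint_{r\le R}|\p\varphi|^2$. We sum over integers $|q_0|\le2T$ with weights $\jb{q_0}^{-1}$, and over dyadic $R\le T$. Elsewhere the weights are $O(1/T)$. The last claim follows from the case $f=0$ by Duhamel's formula.
\end{proof}

\begin{lemma}\label{tri}
For $t\in I_T$,
\begin{equation}\label{ptw}
\begin{split}
|w|&\le Ct^{-1}\bigl(\jb{\sigma}^{-1/2}+\jb{r}^{-1/2}\bigr)\reg{w},\\
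|\cT w|&\le Ct^{-1}\bigl(t^{-1/2}+\jb{r}^{-1/2}\bigr)\reg{w}.
\end{split}
\end{equation}
Consequently, for three such solutions,
\begin{multline*}
\iint\bigl(|\cT w_1||w_2||w_3|+|w_1||\cT w_2||w_3|+|w_1||w_2||\cT w_3|\bigr)\\
\le CT^{-1/2}\reg{w_1}\st{w_2}\st{w_3}.
\end{multline*}
\end{lemma}

\begin{proof}
For $r\le t/2$, both bounds in (\ref{ptw}) follow from Lemma \ref{KS} and (\ref{sob}). For $r\ge t/2$, the first follows from Lemma \ref{KS} and (\ref{trace}). For the second, note that
\[
t(v+\p_ru)=Su+(t-r)\p_ru-tf_1,
\]
that the angular part of $\nabla u$ is $O(r^{-1}(|u|+|\Omega u|))$, and that $|u|+|\Gamma u|+t|f_1|\le Cr^{-1/2}\reg{w}$ by (\ref{sob}). The last claim follows by the Schwarz inequality.
\end{proof}

\section{Local solutions}
By the symmetry of $H^{\mu\nu}$, the quantity
\[
\cK[z]:=\frac12\int\bigl(H^{00}\p_tz\cdot\p_tz-H^{ij}\p_iz\cdot\p_jz\bigr)dx
\]
satisfies
\begin{equation}\label{ident}
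\frac{d}{dt}\cK[z]=\int\Bigl(\bigl(H^{\mu\nu}\p_\mu\p_\nu z+(\p_\mu H^{\mu\nu})\p_\nu z\bigr)\cdot\p_tz
-\tfrac12(\p_tH^{\mu\nu})\p_\mu z\cdot\p_\nu z\Bigr)dx.
\end{equation}
By Lemma \ref{struct}, $\cK[z]$ involves only $\p'z$. If $H=H_0$ and $z=(\gamma,\phi)$ is TT, then $\cK[z]=\frac14\|\p\gamma\|_2^2+\frac12\|\p\phi\|_2^2$ by (\ref{lin}).

\begin{proposition}\label{local}
There is $\e_1>0$ such that, for small $\e=D(u_0,v_0)$, the system $(\ref{a1})$--$(\ref{a3})$ has a unique local solution satisfying $(\ref{gauge})$ and $(u,v)=(u_0,v_0)$ at $t=1$. It can be continued as long as $\|w\|_{H^8}\le\e_1$. The functions $Z^aW$ are continuous in $t$ with values in $L^2$, and $\|Z^aW(1)\|_B\le C\e$.
\end{proposition}

\begin{proof}
Let $4\le m\le90$, and let $w$ be small in $H^8$. By Lemma \ref{struct} and the Moser inequalities,
\[
\|\nabla\Delta^{-1}F\|_{H^m}\le C\bigl(\|F\|_{H^{m-1}}+\|A\|_2+\|Q\|_{6/5}\bigr)\le C\|W\|_{H^4}\|W\|_{H^m},
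\]
and similarly for differences. By the contraction principle, (\ref{ell}) has a unique small solution $e=e(w)\in L^6$. It is a smooth function of $w\in H^m$, and
\begin{equation}\label{tame}
\begin{split}
\|\nabla e(w)\|_{H^m}&\le C\|w\|_{H^4}\|w\|_{H^m},\\
\|\nabla e'(w)z\|_{H^m}&\le C\bigl(\|w\|_{H^4}\|z\|_{H^m}+\|w\|_{H^m}\|z\|_{H^4}\bigr).
\end{split}
\end{equation}
Thus (\ref{hyp}) becomes $\p_tw=\cX(w)$, with $\cX$ smooth from $H^{m+1}$ to $H^m$.

We check that this equation implies all of (\ref{a1}), (\ref{a2}). Regard their right-hand sides as a variation of $(\bar g,\phi,k,\Pi)$. By the equations for $N$ and $\beta$, this variation preserves (\ref{gauge}). It also preserves the constraints. To see this, extend the fields off the slice so that (\ref{evol}) holds to first order in $t$. All of $E_{\mu\nu}$, $E_\phi$ vanish on the slice. By diffeomorphism invariance, $E_{\mu\nu}{}^{;\mu}$ is a multiple of $E_\phi\phi_{;\nu}$, and so $\p_tE_{n\nu}=0$ there. Hence the variation of $(\psi,V)$ solves the linearization of the first two equations in (\ref{ell}). By uniqueness it is the corresponding part of $e'(w)\cX(w)$, as required.

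For $8\le m\le80$, set
\[
\cK_m(w):=\|w\|_2^2+\sum_{|\alpha|=m}\cK[\p_x^\alpha\Psi],
\]
where time derivatives are computed from $\p_tw=\cX(w)$. The difference $\p'\Psi-\p_\circ u$ obeys the bounds (\ref{tame}). Therefore $\cK_m(w)$ is equivalent to $\|w\|^2_{H^m}$, and one integration by parts gives
\[
\cK_m'(w)\Delta w\le-c\|w\|_{H^{m+1}}^2+C\|w\|_{H^m}^2.
\]
By the Moser inequalities, $\p_x^\alpha\cE=0$ gives $\|H^{\mu\nu}\p_\mu\p_\nu\p_x^\alpha\Psi\|_2\le C\|w\|_{H^m}$, and (\ref{tame}) gives $\|\p\p_x^\alpha\Psi\|_2\le C\|w\|_{H^m}$. We use (\ref{ident}) at a single time, for a Taylor polynomial of the formal solution through $w$, and get
\[
|\cK_m'(w)\cX(w)|\le C\|w\|_{H^m}^2.
\]
The solutions of the semilinear parabolic equations $\p_tw=\cX(w)+\nu\Delta w$, $0<\nu<1$, thus satisfy $\frac{d}{dt}\cK_m\le C\cK_m$ uniformly in $\nu$, as long as they are small in $H^8$.

The same computation applies to $\cK[\p_x^\alpha\Psi'(w)z]$, with a large multiple of $\|z\|_{H^{m-1}}^2$ added. For solutions of $\p_tz=\cX'(w)z+h$ it gives
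\[
\|z(t)\|_{H^m}\le C\Bigl(\|z(1)\|_{H^m}+\int_1^t\|h\|_{H^m}d\tau\Bigr)
\]
on bounded intervals, provided $w$ and $\p_tw$ are bounded in $H^{m+3}$. Applied to differences, this yields convergence as $\nu\to0$, and uniqueness among small $H^{20}$ solutions. The bound for $\cK_{80}$ yields the continuation criterion.

Applied to difference quotients, the last estimate shows that the solution is differentiable with respect to parameters in the data and in the action, with a loss of at most two derivatives for each differentiation. Rotations are symmetries of the system, and dilations about $(t,x)=(1,0)$ change the action smoothly. The rotated and dilated data are $C^{18}$ functions of the group parameters with values in $H^{80}$. It follows that $Z^aW$ is continuous in $L^2$, and is $O(\e)$ in $H^5$ at $t=1$. Finally, by (\ref{hyp}) and (\ref{ell}), $Z^aW(1)$ is a sum of functions which are $O(\e\jb{x}^{-2})$ and of terms coming from $F$. The former are $O(\e)$ in the norm $\|\cdot\|_B$, and so are the latter by (\ref{PF}).
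\end{proof}

\section{Bound for $M(t)$}
Let $\cN_n(t)$ be the sum of $\|Z^aW(t)\|_2$ over all $Z^a$ in (\ref{adm}) with $|b|\le n$, and put $\cN:=\cN_{17}$. We also use
\[
M(t):=\sum_{|a|\le16}\bigl(t\|\chi_1Z^aU\|_\infty+t^{1/2}\|\chi_1Z^aW\|_2+t\|\chi_1\nabla Z^aW\|_2\bigr).
\]
Let $\delta>0$ be small, and put $\eta:=\e^{2/3}$. In Sections 4--7 we consider a local solution which satisfies
\begin{equation}\label{boot}
\cN(t)\le\eta t^\delta,\qquad M(t)\le\eta t^{1/8},\qquad1\le t\le T_*.
\end{equation}
We set $\eta_1:=\e+\sup_{[1,T_*]}t^{-\delta}\cN(t)$, so that $\eta^{3/2}\le\eta_1\le2\eta$. The notation
\[
p\preceq q\quad\text{means}\quad p\le Ct^{C_*\delta}q,
\]
with $T$ in place of $t$ for estimates on $I_T$. Here $C_*$ is a numerical constant which may change from line to line, and $C$ is independent of $\e$ and $T_*$.

\begin{proposition}\label{decay}
For $|a|\le19$ and $|c|\le13$, we have
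\begin{gather}
\|Z^aW\|_B+M(t)\preceq\eta_1,\label{d1}\\
\|Z^aA\|_{H^1}+\|Z^aQ\|_2+\|Z^aQ\|_{Y'}+\|Z^aF\|_B\preceq\eta^2t^{-1},\label{d2}\\
\|Z^cU\|_\infty+[Z^cW]\preceq\eta_1t^{-1},\qquad\|Z^cW\|_{L^2(\sigma\ge R)}\preceq\eta R^{-1/2}.\label{d3}
\end{gather}
\end{proposition}

\begin{proof}
In the Leibniz expansion, at most one factor carries more than ten vector fields. Write $U_l$, $W_l$ for $Z^cU$, $Z^cW$ with $|c|\le11$, and $U_h$, $W_h$ for $Z^cU$, $Z^c\tilde W$ with $|c|\le|a|$. By (\ref{boot}) and (\ref{sob}), $U_l$ and $W_l$ are $O(\eta)$. So, with summation understood,
\begin{equation}\label{leib}
|Z^aA|\le C(|U_l||W_h|+|U_h||W_l|),\qquad|Z^aQ|\le C(|W_h|+|U_h||W_l|)|W_l|,
\end{equation}
and $|\nabla Z^aA|$ is bounded by the sum of the two right-hand sides. Note that $\|U_hW_l\|_2\le\|U_h\|_6\|W_l\|_3\preceq\eta^2$. In particular $\|Z^aA\|_{3/2}+\|Z^aQ\|_1\preceq\eta^2$, and (\ref{PF}) gives
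\begin{equation}\label{verylow}
\|P_\lambda Z^aF\|_2\preceq\eta^2\lambda^{3/2},\qquad\|\nabla Z^ae\|_B\preceq\eta_1.
\end{equation}
Together with (\ref{hyp}), this shows that $B_m(t):=\sup_{\tau\le t}\sum_{|a|\le m}\|Z^aW(\tau)\|_B$ is finite for $m\le19$.

\smallskip\noindent{\bf $\cdot$ Estimate for $|a|\le16$.}
We claim that, for $m=16$ and $|a|\le m$,
\begin{equation}\label{claim}
\|Z^aA\|_{H^1}\preceq\eta t^{-1}(B_m+\eta),\qquad\|Z^aQ\|_2+\|Z^aQ\|_{Y'}\preceq\eta^2t^{-1}.
\end{equation}
For $r\ge t/2$, we have $[\chi_2W_l]\preceq\eta t^{-1}$ by (\ref{trace}) and $|U_l|\preceq t^{-1}B_{16}$ by (\ref{logb}), and we apply (\ref{prod}) to (\ref{leib}). For $r\le t/2$, (\ref{boot}) and (\ref{sob}) give
\[
|U_l|+|U_h|+[\chi_1W_l]\preceq\eta t^{-7/8},\qquad\|\chi_1W_l\|_2+\|\chi_1W_h\|_2\preceq\eta t^{-3/8}.
\]
So this region contributes $\preceq\eta^2t^{-5/4}$, and (\ref{claim}) is proved.

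We now apply the usual energy inequality to $P_\lambda Z^aw$. By (\ref{PF}) and (\ref{claim}),
\[
\lambda^{-1/2}\|P_\lambda Z^aw\|_2\preceq\e+\eta^2+\lambda^{1/2}\eta(B_m+\eta).
\]
The left-hand side is also $\preceq\lambda^{-1/2}\eta$. Taking the smaller bound and using (\ref{verylow}), we get $B_m\preceq\eta_1+\eta(B_m+\eta)^{1/2}$, and hence $B_m\preceq\eta_1$. Then (\ref{claim}) and (\ref{PF}) give (\ref{d2}) for $|a|\le m$.

The commutator $[S,P_\lambda]$ is a multiplier of the same kind as $P_\lambda$. By Lemma \ref{KS} for $w$ and by (\ref{ell}) for $\nabla e$, the hypothesis of Lemma \ref{KSLP} therefore holds for $h=Z^cW$, $|c|\le15$, with $K\preceq\eta_1$. This bounds the terms of $M(t)$ of order at most $15$. With (\ref{sob}), (\ref{trace}) and (\ref{logb}), it proves (\ref{d3}).

\smallskip\noindent{\bf $\cdot$ Estimate for $|a|\le19$.}
By (\ref{d3}), (\ref{leib}) and (\ref{prod}), the claim (\ref{claim}) holds for $m=19$. The argument above then gives $B_{19}\preceq\eta_1$ and (\ref{d2}). Lemmas \ref{KS} and \ref{KSLP} now apply up to order $16$, and so $M(t)\preceq\eta_1$.
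\end{proof}

\begin{corollary}
For $|a|\le19$ and $|c|\le10$, we have
\begin{equation}\label{ee}
\|\nabla^2Z^ae\|_B\preceq\eta^2t^{-1},\qquad\|\p_tZ^ce\|_\infty\preceq\eta t^{-3/2},\qquad\st{Z^aw}\preceq\eta.
\end{equation}
For $|a|\le20$ and $|c|\le11$, we have
\begin{equation}\label{ee2}
\|\nabla Z^ae\|_2\preceq\eta^2t^{-1/2},\qquad\reg{Z^cw}\preceq\eta.
\end{equation}
\end{corollary}

\begin{proof}
The bounds for $\nabla^2Z^ae$ and for $w$ follow from (\ref{d2}) and Lemma \ref{ghost}. For $|a|\le19$, (\ref{d2}) and (\ref{verylow}) give $\|P_\lambda\nabla Z^ae\|_2\preceq\eta^2\min\{\lambda^{1/2},t^{-1}\lambda^{-1/2}\}$, which we sum over $\lambda$. If $|a|=20$, then $Z^a$ contains a spatial derivative and we use the bound for $\nabla^2e$. Finally, we write $t\p_t=S-r\p_r$ and use (\ref{d3}) and (\ref{trace}).
\end{proof}

\section{Space-time $L^2$ estimates}
Fix $Z^a=\p_x^\alpha\Gamma^b$. Applying it to $\cE=0$, we get
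\begin{equation}\label{comm}
H^{\mu\nu}\p_\mu\p_\nu Z^a\Psi+\cF_2+\cF_3=0.
\end{equation}
Since the forms $\cE_{ij}$ commute with rotations, $\cF_2$ is a linear combination of terms
\begin{equation}\label{terms}
\cE_{ij}(\p^iZ^{a'}\Psi,\p^jZ^{a''}\Psi),\qquad\alpha'+\alpha''=\alpha,\quad|b'|+|b''|\le|b|.
\end{equation}
Here $a'\ne0$ if $i=0$. The term $\cF_3$ is a sum of products of three or more such factors, with bounded coefficients. No factor $\p^2Z^c\Psi$ with $|c|=20$ occurs. Thus each scalar factor is either
\begin{itemize}
\item a \emph{derivative}, that is, a component of $Z^c\p'\Psi$ with $Z^c$ as in (\ref{adm}), or
\item a \emph{potential}, that is, a component of $\Gamma^c\Psi$ or $\p_t\Gamma^c(N,\beta)$ with $|c|\le17$.
\end{itemize}
By Lemma \ref{struct}, every product contains a derivative. We call a derivative \emph{low} if $|c|\le11$, and a potential low if $|c|\le10$. In each product at most one factor is not low.

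By (\ref{a1}) and (\ref{hyp}), a derivative which is a component of $\p^j\p_x^{\alpha'}\Gamma^{b'}\Psi$ equals the same component of $\p_\circ^j\p_x^{\alpha'}\Gamma^{b'}u$, plus a remainder $\rho$. The remainder is made of terms $\nabla Z^ce$, $Z^cA_i$, $\PP Z^cA_i$ with $|c|\le20$, and $\PP Z^cF$ with $|c|\le19$. By (\ref{d2}), (\ref{ee}), (\ref{ee2}) and (\ref{sob}),
\begin{equation}\label{rem}
\|\rho\|_2\preceq\eta^2t^{-1/2},\qquad\text{and}\quad|\rho|\preceq\eta^2t^{-1}\jb{r}^{-1/2}\ \text{ for a low derivative.}
\end{equation}
Since $\p'\Psi=c(U)W$, low derivatives obey the bounds (\ref{d3}) for $W$. So (\ref{prod}) and Proposition \ref{decay} give
\begin{equation}\label{crude}
\|\cF_2\|_2\preceq\eta^2t^{-1},\qquad\|\cF_3\|_2\preceq\eta^3t^{-2},\qquad|H-H_0|+|\p H|\preceq\eta t^{-1}.
\end{equation}

\begin{proposition}\label{top}
The bound $\st{Z^aw}\preceq\eta$ holds also for $Z^a=\p_x^\alpha\Gamma^b$ with $|a|=20$.
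\end{proposition}

\begin{proof}
Put $z=Z^a\Psi$ and $z_0=Z^au$. Since $|\alpha|\ge3$, (\ref{ee}) gives $\|\p(z-z_0)\|_2\preceq\eta^2t^{-1}$. Each multiplier of Lemma \ref{ghost} has the form $\mathcal M=m^\mu\p_\mu+m$, with $|m^\mu|+|\p m^\mu|+\jb{r}(|m|+|\p m|)\le C$. As $H^{\mu\nu}$ is symmetric, integration by parts turns
\[
\iint H^{\mu\nu}\p_\mu\p_\nu z\cdot\mathcal Mz
\]
into boundary and space-time integrals of quadratic forms in $(\p z,z/r)$, whose coefficients are bounded linear functions of $(H,\p H)$. By (\ref{crude}) and the Hardy inequality, replacing $(H,z)$ by $(H_0,z_0)$ changes them by $\preceq\eta^3$. The displayed integral is itself $\preceq\eta^3$, by (\ref{comm}) and (\ref{crude}). In view of (\ref{lin}), we may apply (\ref{mult}) to $\varphi=(Z^a\gamma/\sqrt2,Z^a\phi)$. Since $\|\p_tZ^au-Z^av\|_2\preceq\eta^2t^{-1}$, the claim follows.
\end{proof}

\section{Estimate of the low frequencies}
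By (\ref{d2}), there is a numerical constant $C_0\ge1$ such that
\begin{equation}\label{C0}
\|Z^aQ\|_{Y'}\le C\eta^2t^{-1+C_0\delta},\qquad|a|\le19.
\end{equation}
We put
\[
\theta:=\frac1{40C_0},\qquad\kappa:=\frac\theta{21},\qquad\lambda_T:=T^{-1+\kappa},
\]
and suppose that $\delta$ is small compared with $\kappa$. On $I_T$, we write $P_{\rm lo}:=\sum_{\lambda\le\lambda_T}P_\lambda$ and $P_{\rm hi}:=1-P_{\rm lo}$. Define
\[
\Theta(t):=\sum_{|a|\le18}\ \sup_{r\ge t/2}\|P_{\rm lo}Z^aU(t)\|_\omega.
\]
Proposition \ref{decay} gives only $\Theta\preceq\eta t^{-1}$. We need an exponent much smaller than $\delta$.

\begin{proposition}\label{low}
There holds $\int_{I_T}\Theta(t)\,dt\le C\eta T^{\delta/20}$.
\end{proposition}

Let $\Sigma:=\{x:|r-t|\le t^{1/2}/2\}$, and collect the error terms in
\begin{multline*}
\cR(t):=\eta^2t^{-1/7}+\sum_F\sum_{|a|\le18}\Bigl(\|Z^aA\|_{3/2}+\|Z^aQ_F\|_{L^1(\R^3\setminus\Sigma)}\\
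+\|Z^aQ_F-c_F(\omega)Z^aQ_\varrho\|_{L^1(\Sigma)}\Bigr).
\end{multline*}

\begin{lemma}\label{err}
There holds $\int_{I_T}\cR(t)\,dt\le C\eta^2T^{6/7}$.
\end{lemma}

\begin{proof}
We use the notation of (\ref{leib}). By (\ref{logb}), (\ref{d1}), (\ref{d3}) and interpolation,
\[
\|Z^aA\|_{3/2}\le C\bigl(\|U_l\|_6\|W_h\|_2+\|U_h\|_4\|W_l\|_{12/5}\bigr)\preceq\eta^2t^{-1/6}.
\]
Similarly $\|Z^a(Q-Q^{(2)})\|_1\preceq\eta^3t^{-1/3}$. By (\ref{ee2}), the terms of $Z^aQ^{(2)}$ containing $\nabla e$ are $\preceq\eta^3t^{-1/2}$ in $L^1$. By (\ref{d3}), the region outside $\Sigma$ contributes $\preceq\eta^2t^{-1/4}$.

It remains to treat the terms quadratic in $(w,\nabla w)$ on $\Sigma$. Lemma \ref{null} (ii) holds separately for the parts of $Q^{(2)}$ with a given number of derivatives, and $Z^a$ acts on each part by the Leibniz rule, with constants independent of $F$. So what remains of $Z^aQ_F-c_FZ^aQ_\varrho$ is a sum of bilinear forms which vanish on pairs of plane waves of direction $\omega$. By (\ref{jet}), it is bounded by terms $|\cT Z^cw||Z^{c'}w|$ with $|c|,|c'|\le19$. Since $\jb{\sigma}\le CT^{1/2}$ on $\Sigma$, their space-time integral is $\preceq\eta^2T^{3/4}$ by (\ref{ee}).
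\end{proof}

\begin{proof}[Proof of Proposition \ref{low}]
Let $t\in I_T$, $\lambda\le\lambda_T$ and $|a|\le18$. Put
\[
p_\lambda:=\min\{\lambda^{3/2},\lambda^{1/2}/T\},\qquad\text{so that}\quad\lambda^{3/2}\le T^\kappa p_\lambda.
\]
We first show
\begin{equation}\label{key}
\|P_\lambda Z^aF(t)\|_2\le Cp_\lambda\zeta(t),\qquad\zeta(t):=\eta^2T^{\delta/40}+T^{2\kappa}\cR(t).
\end{equation}
By duality, we must bound $\int\varphi\cdot Z^aF(t)\,dx$ for $\varphi=P_\lambda\varphi_0$, $\|\varphi_0\|_2=1$. Choose $\chi\in C_0^\infty((1/4,2))$ equal to $1$ on $[1/2,3/2]$. For $T^\theta\le\tau\le t$, set
\[
\Phi(\tau,x):=\chi(r/\tau)\,c_F(\omega)\cdot\varphi(tx/\tau),\qquad m(\tau):=\int\Phi\,Z^a\varrho(\tau)\,dx.
\]
By Bernstein's inequality, $|\nabla^j\Phi|\le C\lambda^{3/2}(T^\kappa/\tau)^j$ and $\|\nabla\varphi\|_3\le C\lambda^{3/2}$. We write $F$ and $\varrho$ as $\dv A+Q$ and integrate the divergences by parts. This gives
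\begin{equation}\label{m1}
\Bigl|\int\varphi\cdot Z^aF(t)\,dx-m(t)\Bigr|\le C\lambda^{3/2}T^\kappa\cR(t).
\end{equation}
Since $\Phi$ depends only on $x/\tau$, the conservation law (\ref{cons}) yields
\[
m'(\tau)=\int\nabla\Phi\cdot\Bigl(Z^aJ-\frac x\tau Z^a\varrho\Bigr)dx+\int\bigl((\Delta\Phi)\Id-\nabla^2\Phi\bigr)\cdot Z^aA_1\,dx.
\]
Now $c_J=\omega$, and $|x/\tau-\omega|\le\tau^{-1/2}$ on $\Sigma$. So the leading terms cancel. Integrating the divergences by parts again, we get $|m'(\tau)|\le C\lambda^{3/2}T^{2\kappa}\tau^{-1}\cR(\tau)$. By Lemma \ref{err} and $\theta/7=3\kappa$,
\begin{equation}\label{m2}
|m(t)-m(T^\theta)|\le C\eta^2\lambda^{3/2}T^{2\kappa-\theta/7}\le C\eta^2p_\lambda.
\end{equation}
At $\tau=T^\theta$, we have $\|\Phi\|_Y\le C\tau p_\lambda$ by (\ref{bern}), and $\|Z^aA\|_{3/2}\le C\eta^2\tau^{-1/7}$. Hence (\ref{C0}) gives
\begin{equation}\label{m3}
|m(T^\theta)|\le\|\Phi\|_Y\|Z^aQ_\varrho\|_{Y'}+\|\nabla\Phi\|_3\|Z^aA\|_{3/2}\le C\eta^2p_\lambda T^{\delta/40}.
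\end{equation}
The estimates (\ref{m1})--(\ref{m3}) prove (\ref{key}).

By Lemma \ref{err}, $\int_{I_T}\zeta\,dt\le C\eta^2T^{1+\delta/40}$. Since $\lambda_T$ decreases in $T$, (\ref{key}) holds for the same $\lambda$ on all earlier dyadic intervals. The energy inequality for (\ref{hyp}), and (\ref{ell}), therefore give
\[
\|P_\lambda\nabla Z^au(t)\|_2\le C\lambda^{1/2}\bigl(\e+\eta^2T^{\delta/40}\bigr),\qquad
\|P_\lambda\nabla Z^ae(t)\|_2\le C\lambda^{1/2}\zeta(t).
\]
By (\ref{bern}), we conclude that
\[
\Theta(t)\le C(\e+\zeta(t))\sum_{\lambda\le\lambda_T}\min\{\lambda,T^{-1}\}\le C(\e+\zeta(t))T^{-1}\log(2T).
\]
Integration over $I_T$ completes the proof.
\end{proof}

\section{Energy estimate}
\begin{proposition}\label{energy}
For $0\le n\le17$ and $1\le t\le T_*$, we have $\cN_n(t)\le C\e t^{n\delta/20}$.
\end{proposition}

To prove this, fix $Z^a=\p_x^\alpha\Gamma^b$ with $|b|\le n$. Since $\p_tN$ need not be square integrable, we apply (\ref{ident}) to
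\[
z:=Z^a\Psi-z_1,\qquad z_1:=\sum_{\lambda\le1}P_\lambda Z^a\Psi_e.
\]
We have
\begin{equation}\label{zu}
\|\p(z-Z^au)\|_2+\|\p z-\p_\circ Z^au\|_2\preceq\eta^2t^{-1}.
\end{equation}
This follows from (\ref{d2}) and (\ref{ee}), because $z-Z^au$ has no low frequencies, and $|\alpha|\ge2$ when $|a|\ge19$. In particular
\begin{equation}\label{coer}
\tfrac14\|Z^aw\|_2^2\le\cK[z]+C\eta^3,\qquad\cK[z](1)\le C\e^2.
\end{equation}
We call a term on the right-hand side of (\ref{ident}) \emph{negligible} if its absolute value, integrated over $I_T$, is $\preceq\eta^3T^{-\kappa/2}$. Summed over dyadic $T$, such terms give $O(\eta^3)$.

\smallskip\noindent{\bf $\cdot$ Reduction to trilinear terms.}
By (\ref{comm}),
\[
H^{\mu\nu}\p_\mu\p_\nu z=-\cF_2-\cF_3-H^{\mu\nu}\p_\mu\p_\nu z_1.
\]
The last term involves only $\p\p'z_1$, which is $\preceq\eta^2t^{-1/2}$ in $L^2$ as in (\ref{rem}). Also, $H_0^{\mu\nu}\p_\mu\p_\nu z_1$ is orthogonal to $\p_tZ^au$. So this term is negligible, by (\ref{crude}) and (\ref{zu}). The same is true of $\cF_3$. With negligible errors, we may further replace $\p z$ by $\p_\circ Z^au$, and $\p H$ by its part linear in $\Psi$.

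We are left with the products of (\ref{terms}) with $Z^av$, and with the last two terms of (\ref{ident}). The latter contain two factors $\p_\circ Z^au$ and a low factor $\p\Psi$ or $\p^3\Psi$. The linear part of $H$ is determined by $\cE_{02}$ and $\cE_{22}$. Hence, by Lemma \ref{null} (i), \emph{each of these trilinear forms vanishes on plane waves of a common direction}. In each term, we call one factor $\p_\circ Z^au$ the multiplier. The other two factors are derivatives or potentials in the sense of Section 5. At least one of them is low, and at most one is a potential.

We will use the following consequence of (\ref{ee}) and Proposition \ref{top}. If $|h_1|\preceq K_1t^{-1}\jb{r}^{-1/2}$ and $\|h_2\|_2\preceq K_2$, then
\begin{equation}\label{kss}
\iint|h_1||h_2||Z^aw|\preceq\eta K_1K_2T^{-1/2}.
\end{equation}
Note also that $T^{-1/2}\lambda_T^{-1/2}=T^{-\kappa/2}$.

\smallskip\noindent{\bf $\cdot$ Low frequencies of the potentials.}
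A term containing a low potential $\p_t\Gamma^c(N,\beta)$ is negligible by (\ref{ee}). Every other potential $p$ occurs in a term (\ref{terms}) and carries $\Gamma^c$ with $|c|\ge1$. The derivative $h$ which accompanies it therefore carries at most $n-1$ fields $\Gamma$. We split $p=P_{\rm lo}p+P_{\rm hi}p$.

By (\ref{d1}), $\|P_{\rm lo}p\|_\infty\preceq\eta\lambda_T$. Also $\|\chi_1h\|_2\preceq\eta t^{-1/2}$. If $h$ is low, this follows from (\ref{d3}). Otherwise $h$ is a second derivative, and it follows from Lemma \ref{KS} and (\ref{rem}). So the contribution of $P_{\rm lo}p$ from $r\le t/2$ is negligible. For $r\ge t/2$, we have
\begin{equation}\label{long}
\|\chi_2(P_{\rm lo}p)h\|_2\le C\Theta(t)\bigl(\cN_{n-1}(t)+\eta^2\bigr).
\end{equation}
Indeed, if $|c|\le15$, we estimate $P_{\rm lo}p$ in $L^\infty(S^2)$. If $|c|\ge16$, then $n\ge16$, $|\alpha|\le4$, and $h$ carries at most one field $\Gamma$, so we estimate $h$ in $L^\infty(S^2)$.

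\smallskip\noindent{\bf $\cdot$ The other terms involving $e$.}
By (\ref{d1}) and (\ref{ee}),
\begin{gather*}
\|P_{\rm hi}p\|_2\preceq\eta\lambda_T^{-1/2},\\
\|P_{\rm hi}Z^ce\|_Y\preceq\eta^2T^{-\kappa},\qquad\|\nabla P_{\rm hi}Z^ce\|_2\preceq\eta^2\lambda_T^{-1/2}t^{-1}\qquad(|c|\le19).
\end{gather*}
Consider the part of $P_{\rm hi}p$ coming from $\Psi_e$. If $h$ is low, it is negligible by the bound in $Y$ and (\ref{prod}). If $p$ is low, it is negligible by (\ref{sob}) and (\ref{kss}), with $K_1=\eta^2\lambda_T^{-1/2}$.

Next we remove the remainders $\rho$ from the derivatives. If the derivative is low, we use the pointwise bound in (\ref{rem}) and (\ref{kss}), with $K_2=\eta\lambda_T^{-1/2}$. If it is not low, we use the $L^2$ bound in (\ref{rem}), the other factor being $\preceq\eta t^{-1}$ in $L^\infty$. In both cases the error is negligible.

\smallskip\noindent{\bf $\cdot$ The null forms.}
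Only the factors $\p_\circ^jZ^cu$ $(j\ge1)$ and $P_{\rm hi}\Gamma^cu$ remain. We write
\[
P_{\rm hi}\Gamma^cu=\sum_{l=1}^3\p_lu^l,\qquad(u^l,v^l):=\p_l\Delta^{-1}P_{\rm hi}\Gamma^c(u,v).
\]
The pairs $u^l$, $v^l$ are TT and solve a system of the form (\ref{hyp}). Put $w^l:=(\nabla u^l,v^l)$. The bounds for $\|\cdot\|_B$ in (\ref{d1}), (\ref{d2}), together with Lemma \ref{ghost}, give
\[
\st{w^l}\preceq\eta\lambda_T^{-1/2},\qquad\text{and}\quad\reg{w^l}\preceq\eta\lambda_T^{-1/2}\ \text{ if }|c|\le10.
\]
Now (\ref{jet}) applies to all three factors. Since the trilinear form vanishes on plane waves, it is bounded by the integrand in Lemma \ref{tri}, where we take the low factor as $w_1$. At most one of the three factors is of the type $w^l$. By (\ref{ee}), (\ref{ee2}) and Proposition \ref{top}, the integral is $\preceq\eta^3T^{-1/2}\lambda_T^{-1/2}$. So these terms are negligible too.

\smallskip
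We can now finish the proof of Proposition \ref{energy}. The only contribution which is not negligible is (\ref{long}), and it is absent for $n=0$. The terms of $\cN_n$ containing $\nabla e$ are $O(\eta^2)$ by (\ref{ee2}). Those containing $\p_t$ are reduced to the others by (\ref{hyp}) and (\ref{d2}), again with an error $O(\eta^2)$. Put $\cN_n^*(t):=\sup_{[1,t]}\cN_n$, and recall $\eta^3=\e^2$. From (\ref{coer}) and Proposition \ref{low}, we obtain $\cN_0^*\le C\e$ and
\[
\cN_n^*(t)^2\le C\e^2+C\eta t^{\delta/20}\bigl(\cN_{n-1}^*(t)+\eta^2\bigr)\cN_n^*(t),\qquad n\ge1.
\]
The proposition follows by induction on $n$.\qed

\section{Proof of Theorem \ref{main}}
We fix $\delta$ so that $C_*\delta<\min\{\kappa/4,\delta_0\}$ for all the constants $C_*$ that occur. By Proposition \ref{local}, if $\e>0$ is small, then (\ref{boot}) and $\|w\|_{H^8}\le\e_1$ hold on some interval $[1,T_*]$. On any such interval, Proposition \ref{energy} gives
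\[
\cN_0(t)\le C\e,\qquad\cN(t)\le C\e t^{17\delta/20}.
\]
Thus $\eta_1\le C\e$, and (\ref{d1}) gives $M(t)\le C\e t^{1/8}$. For small $\e$, all three assumed inequalities therefore hold with an additional factor $1/2$. By continuity and Proposition \ref{local}, the solution exists and satisfies them for all $t\ge1$. Reversing time and translating the initial time back to $0$, we obtain a global solution. The estimate (\ref{final}) follows from the bound for $\cN_0$ and from (\ref{d3}). As $g$ is uniformly close to $g_0$, the slices $t=\mathrm{const}$ are Cauchy hypersurfaces.

It remains to prove completeness, and it suffices to do so in the future. Let $(t,x(t))$, $t\ge1$, be a causal geodesic with affine parameter $s$, and let a dot denote $d/dt$. Then $|\dot x|\le1+d(t)$ for a function $0\le d\preceq\eta t^{-1}$. The quantity $p_0:=-g_{0\mu}\,dx^\mu/ds$ is comparable to $dt/ds$, and the geodesic equation gives
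\[
\Bigl|\frac d{dt}\log p_0\Bigr|\le C|\p_tg_{\mu\nu}\,\dot x^\mu\dot x^\nu|
\preceq|\p_t\gamma_{ij}\,\dot x^i\dot x^j|+t^{-3/2}.
\]
Here we have used (\ref{d3}) and (\ref{ee}). For $r\le t/2$, the identity $t\p_t=S-r\p_r$ and (\ref{ptw}) give $|\p_t\gamma|\preceq t^{-3/2}$. For $r\ge t/2$, (\ref{jet}), (\ref{ptw}) and (\ref{rem}) show that $\p_tu$ differs by $\preceq t^{-3/2}$ from an element of $\TT$ of size $\preceq t^{-1}\jb{\sigma}^{-1/2}$. Elements of $\TT$ act only on the angular part of $\dot x$. With $q:=t-r$, the square of this part is
\[
|\dot x|^2-\dot r^2\le3(\dot q+d),
\]
and $0\le\dot q+d\le3$. Thus
\[
\Bigl|\frac d{dt}\log p_0\Bigr|\preceq t^{-3/2}+t^{-1}\jb{q}^{-1/2}(\dot q+d).
\]
On $I_T$ the function $q$ changes by $O(T)$, so the integral of the right-hand side over $I_T$ is $\preceq T^{-1/2}$. Hence $dt/ds$ is bounded. The geodesic therefore continues for all $t$, and $s\to\infty$ as $t\to\infty$. This proves Theorem \ref{main}.\qed

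\end{document}
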